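# A counterexample to Anderson's conjecture on involutions of the Hilbert cube

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an involution of the Hilbert cube that has exactly one fixed point and is not conjugate to $x\mapsto -x$. This disproves a conjecture made by R. D. Anderson in 1966. More generally, every nontrivial compact Lie group has a nonstandard based-free action on the Hilbert cube. We also extend the theorem of Higueras-Montaño and Jonard-Pérez on the polar involution of convex sets to involutions that reverse inclusion only near their fixed body. Reversing inclusion everywhere except near the fixed body does not suffice.

## 1. Introduction

Let $Q=[-1,1]^{\mathbb N}$ and $\sigma(x)=-x$. An action is *based-free* if it has one fixed point and is free elsewhere. For a nontrivial compact Lie group $\Gamma$, the product $Q_\Gamma=\operatorname{Cone}(\Gamma)^{\mathbb N}$ is a Hilbert cube with a based-free action. Actions conjugate to this one are called *standard*. For $\Gamma=\mathbb Z/2$ the standard action is $\sigma$. Anderson conjectured that every based-free involution of $Q$ is standard.

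**Previous results.** Wong [Wo] proved that a based-free involution of $Q$ is standard if its fixed point has a basis of invariant contractible open neighbourhoods. West and Wong [WW] proved that a based-free action of a finite group on $Q$ is standard if and only if its orbit space is an absolute retract (AR). Further criteria are due to Berstein and West [BW] and Antonyan [A2], and West [We] treated involutions of hyperspaces.

Higueras-Montaño and Jonard-Pérez [HJ] studied the space $\mathcal K_0^d$, $d\ge2$, of closed convex subsets of $\mathbb R^d$ containing $0$, with the Attouch–Wets topology. They proved that it is a Hilbert cube. They also proved that polarity, and every inclusion-reversing involution of $\mathcal K_0^d$ with a unique fixed point, is standard.

Van Mill and West [MW1] disproved the analogue of the conjecture for the noncompact space $\ell^2$. In October 2026 they recorded the conjecture for $Q$ as still open [MW2].

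**New results.**

**Theorem A.** *Every nontrivial compact Lie group has a based-free action on $Q$ whose fixed point has no basis of invariant contractible open neighbourhoods. This action is not standard. In particular, Anderson's conjecture is false.*

For a finite group, the orbit space of this action is not an AR, by [WW]. Hence the cube is not an equivariant AR [A1, Theorem 8], although the fixed set of every subgroup is an AR. So Jaworowski's problem (see [A3]) also has a negative answer, even for compact spaces and the group $\mathbb Z/2$.

**Theorem B.** *Let $d\ge2$.*

1. *Let $\beta$ be a continuous involution of $\mathcal K_0^d$ whose only fixed point is a compact convex set $K$ with $0\in\operatorname{int}K$. If $\beta$ reverses inclusion on some neighbourhood of $K$, then $\beta$ is standard.*
2. *For every neighbourhood $\mathcal U$ of the unit ball $\mathbb B$, there is a continuous involution of $\mathcal K_0^d$ that fixes only $\mathbb B$, equals polarity outside $\mathcal U$, and is not conjugate to polarity.*

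Part 1 is a short consequence of Wong's criterion. It contains the conjugacy statements in [HJ, Theorem 1 and Corollary 3], where the fixed point is an ellipsoid. Theorem A and part 2 rest on the following result.

**Theorem C.** *Let $G$ be a subgroup of prime order of a compact Lie group $\Gamma$. There are a finite pointed complex $A_1$ and a sequence of pointed $G$-maps between finite based-free $G$-CW complexes*
$$\Gamma_+\wedge A_1=Y_1\longleftarrow Y_2\longleftarrow Y_3\longleftarrow\cdots$$
*with the following properties.*

1. *Each $Y_{n+1}\to Y_n$ is pointed null-homotopic when the action is forgotten.*
2. *No composite $f_n:Y_n\to Y_1$ factors equivariantly through a pointed $G$-space whose underlying space is contractible.*

**Method.** We detect $f_n$ in $v_n$-periodic homotopy, so the chromatic height rises by one at each step. A $v_{n-1}$-periodic class yields a nonequivariantly null map with an adjoint that is essential on fixed points. Tate blueshift turns this fixed-point information into information at height $n$. That information survives when the source is replaced by a finite based-free complex.

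The use of periodicity to build pathological compacta is familiar from Taylor's example [T]. Our invariant is modelled on the comparison map of Behrens and Rezk [BR]. Lemmas 1 and 2 use the blueshift arguments of [GS, HoS, B+] and the vanishing arguments of [MNN].

## 2. Conventions and quoted results

In §§2–5 we work in $\infty$-categories, spaces and maps are pointed, and we often omit $\Sigma^\infty$. We write $F(-,-)$ for function spectra and $\mathbb S$ for the sphere spectrum.

Let $G$ have prime order $p$. Write its complex regular representation as $\rho=\mathbb C\oplus\lambda$, and let $U_q$ be the unit sphere of $q\lambda$. Each $U_q$ is free, $\bigcup_q U_q=EG$, and $S^{q\lambda}/S^0\cong\Sigma U_{q+}$.

A *Borel* spectrum is a functor $BG\to\mathrm{Sp}$. Its Tate spectrum is
$$N^{tG}=\operatorname*{colim}_r\,(S^{r\lambda}\wedge N)^{hG}.\tag{1}$$
The geometric fixed points of a genuine equivariant spectrum are denoted $(-)^{\phi G}$. Nonequivariant objects carry the trivial action. The space $\operatorname{Map}(C,Y)$ carries the conjugation action, with fixed set $\operatorname{Map}^G(C,Y)$.

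Let $E_n$ be Morava $E$-theory of height $n\ge1$ over $\mathbb F_p$, and let $I_m=(p,v_1,\dots,v_{m-1})$. Let $K(n)$ be Morava $K$-theory and $T(n)$ a $v_n$-telescope. Every $K(n)$-local spectrum is $T(n)$-local. We use the following facts.

**(F1) Periodicity** ([HS]; [K, §2.3]). A finite spectrum $A$ of type $n$ has a $v_n$ self-map $v:\Sigma^eA\to A$ with $e>0$, which is a $K(n)$-equivalence. After enough suspensions, $v$ is a map of finite complexes. There is a sequence of finite type $n$ spectra whose colimit maps to $\mathbb S$ by a $K(n)$-equivalence. Consequently every spectrum receives a $K(n)$-equivalence from a filtered colimit of finite spectra of type at least $n$.

**(F2) The Bousfield–Kuhn functor** [K, Theorem 1.1 and §3]. There is a functor $\Phi_n$ from pointed spaces to $T(n)$-local spectra that preserves finite limits and filtered colimits. It satisfies $\Phi_n\Omega^\infty\simeq L_{T(n)}$. If $A$ is a finite complex of type $n$ with a $v_n$ self-map $\Sigma^eA\to A$, then, naturally in $Z$,
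$$[A,\Phi_nZ]\cong\operatorname*{colim}_i\,[\Sigma^{ei}A,Z].$$

**(F3) Arone–Mahowald** [AM, §4]. Let $P_m$ be the Goodwillie tower of the identity, with $P_1=\Omega^\infty\Sigma^\infty$ and layers $\Omega^\infty(\partial_m\wedge Z^{\wedge m})_{h\Sigma_m}$. If $Z$ is an odd-dimensional sphere, then $\Phi_nZ\to\Phi_nP_{p^n}Z$ is an equivalence.

**(F4) Tate vanishing** [GS, HoS]. For a $K(n)$-local Borel spectrum $N$, the norm $N_{hG}\to N^{hG}$ is a $K(n)$-equivalence.

**(F5) No phantom classes.** The functor $E_n^0(-)$ turns filtered colimits into limits. Indeed, $E_n$ is the limit of the spectra $E_n/(p^k,u_1^k,\dots,u_{n-1}^k)$, which have finite homotopy groups. It is therefore the Brown–Comenetz dual of a spectrum $J$, and $E_n^0(N)=\operatorname{Hom}(\pi_0(N\wedge J),\mathbb Q/\mathbb Z)$.

Applying $\Phi_n$ to $Z\to\Omega^\infty\Sigma^\infty Z$ gives a natural map $\eta:\Phi_nZ\to L_{T(n)}\Sigma^\infty Z$. A stable map $Z\to N$ with $K(n)$-local target therefore *induces* a map $\Phi_nZ\to N$. This is $\Phi_n$ applied to the adjoint $Z\to\Omega^\infty N$. Put
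$$\widehat\Phi_nZ=L_{K(n)}(E_n\wedge\Phi_nZ).$$
For finite $Z$, the map $\eta$ extends to an $E_n$-linear map $\hat\eta:\widehat\Phi_nZ\to E_n\wedge Z$.

Finally, a reduced functor $\mathcal F$ from pointed spaces to spectra has *assembly maps* $B\wedge\mathcal F(Z)\to\mathcal F(B\wedge Z)$. They are natural in $B$, $Z$ and $\mathcal F$, hence Borel equivariant when $G$ acts on $B$ and $Z$.

## 3. Three lemmas on Tate spectra

In this section $n\ge2$ and $E=E_n$. Let $w(x)$ be the Weierstrass polynomial of the $p$-series of $E$. It has degree $p^n$, and $E^0BG=E^0[x]/(w)$. Over the domain $E^0/I_{n-1}=\mathbb F_p[[u_{n-1}]]$, it is a polynomial of degree $p$ in $x^{p^{n-1}}$, and the coefficient of $x^{p^{n-1}}$ is nonzero.

**Lemma 1.** *Let $N$ be a finite spectrum. If $z\in\pi_0N$ has nonzero image in $(E_{n-1})_0N$, then it has nonzero image in $(E^{tG})_0N$.*

*Proof.* The image of $z$ in $BP_*N$ is primitive, so it generates a finitely presented subcomodule $BP_*/\mathfrak a$. By Landweber's filtration theorem, this comodule has a finite filtration whose quotients are shifts of modules $BP_*/I_{m_i}$ (see [La]).

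For a Landweber exact theory $E'$, the functor $E'_*\otimes_{BP_*}-$ is exact on such comodules. Thus $z$ has nonzero image in $E'_*N$ exactly when $E'_*/I_{m_i}\ne0$ for some $i$. The hypothesis says that some $m_i\le n-1$.

The ring $\pi_0E^{tG}=(E^0[x]/(w))[x^{-1}]$ is flat over $E^0$, so $E^{tG}$ is Landweber exact. This ring is nonzero modulo $I_{n-1}$, because $w$ has a nonzero root in an algebraic closure of $\mathbb F_p((u_{n-1}))$. ∎

For the next two lemmas, let $A$ be a finite complex of type $n-1$, and put $\operatorname{End}A=F(A,A)$. For $m\ge2$, let $\nu$ be the reduced real permutation representation of $\Sigma_m$. Let $\xi=\rho\otimes_{\mathbb R}\nu$, a representation of $G\times\Sigma_m$.

**Lemma 2.** *For some $t\ge1$, the inclusion $S^0\to S^{t(\xi\oplus\lambda)}$ becomes null, as a map of Borel $(G\times\Sigma_m)$-spectra, after smashing with $E\wedge\operatorname{End}A$.*

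*Proof.* Let $\underline E$ be the Borel-complete genuine $(G\times\Sigma_m)$-spectrum associated with $E$. It suffices to show that
$$S^{\infty(\xi\oplus\lambda)}\wedge\underline E\wedge\operatorname{End}A=0.$$
The unit then dies at a finite stage by compactness, and the ring structure gives the assertion. Vanishing can be checked on geometric fixed points. So we show that every subgroup $H$ satisfies either $(\xi\oplus\lambda)^H\neq0$ or $\underline E^{\phi H}\wedge\operatorname{End}A=0$.

*Case 1: $H$ is not an abelian $p$-group.* Then $\underline E^{\phi H}=0$ [MNN]. We recall why. If $H$ is not a $p$-group, the transfer of $1$ from a Sylow $p$-subgroup is a unit of $E^0BH$, and it dies in geometric fixed points. If $H$ is nonabelian, take an irreducible complex representation $V$ of dimension at least two. The projective bundle theorem makes $\underline E$ an $H$-equivariant retract of $F(\mathbb P(V)_+,\underline E)$, and $\mathbb P(V)^H=\emptyset$.

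*Case 2: $H$ is a noncyclic abelian $p$-group.* There are at least $p^2$ characters $\chi$ of $H$ with $\chi^p=1$. Their Euler classes $x_\chi$ are roots of $w$. For $\chi\ne\chi'$, the difference $x_\chi-x_{\chi'}$ is a unit multiple of $x_{\chi/\chi'}$, which is invertible in $\pi_0\underline E^{\phi H}$.

In a field where $I_{n-1}$ vanishes, $w$ has at most $p$ distinct roots. Hence $I_{n-1}$ generates the unit ideal of $\pi_0\underline E^{\phi H}$. Since $A$ has type $n-1$, a power of $I_{n-1}$ vanishes in $\pi_0(E\wedge\operatorname{End}A)$. So the ring spectrum $\underline E^{\phi H}\wedge\operatorname{End}A$ is zero.

*Case 3: $H$ is a cyclic $p$-group, generated by $(g,s)$.* If $g=1$, then $\lambda^H\ne0$. Otherwise every $p$-th root of unity is an eigenvalue of $g$ on $\rho$. The permutation $s$ is trivial or has a cycle of length divisible by $p$. In either case some $p$-th root of unity is an eigenvalue of $s$ on $\nu\otimes\mathbb C$. Hence $\xi^H\ne0$. ∎

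**Lemma 3.** *There is $k\ge0$ with the following property. Let $s\ge2k+3$ and $X=S^{k\lambda}\wedge\Sigma^sA$, so that $X^G=\Sigma^sA$. Then the canonical map $X^G\to(E\wedge X)^{tG}$ lifts through*
$$\hat\eta^{\,tG}:(\widehat\Phi_nX)^{tG}\longrightarrow(E\wedge X)^{tG}.$$

*Proof.* Put $V_k=\mathbb R^3\oplus k\rho=\mathbb R^{2k+3}\oplus k\lambda$, which has odd real dimension. Define Borel spectra
$$\Psi_m(k)=S^{-V_k}\wedge\Phi_nP_m(S^{V_k}).$$
Assembly with $S^\rho$ gives maps $\Psi_m(k)\to\Psi_m(k+1)$, compatible as $m$ varies. For $m=1$ this is the constant sequence $L_{T(n)}\mathbb S$. For $m\ge2$, the fibre of $\Psi_m(k)\to\Psi_{m-1}(k)$ is
$$\Lambda_m(k)=L_{T(n)}\big(\partial_m\wedge S^{V_k\otimes\nu}\big)_{h\Sigma_m}.$$
Assembly for $Z\mapsto Z^{\wedge m}$ is given by the diagonal $S^\rho\to(S^\rho)^{\wedge m}=S^\rho\wedge S^\xi$. So $\Lambda_m(k)\to\Lambda_m(k+1)$ is induced by $S^0\to S^\xi$.

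Consider the exact functor on Borel spectra
$$\tau(N)=\big(\operatorname{End}A\wedge L_{K(n)}(E\wedge N)\big)^{tG}.$$
Smash the null map of Lemma 2 with $\partial_m\wedge S^{V_k\otimes\nu}$, take $\Sigma_m$-homotopy orbits, and localize at $K(n)$. This shows that $\tau$ sends
$$\Lambda_m(k)\to\Lambda_m(k+t)\to S^{t\lambda}\wedge\Lambda_m(k+t)$$
to a null map. By (1), $\tau$ sends the second arrow to an equivalence. Thus $\operatorname{colim}_k\tau\Lambda_m(k)=0$ for each $m\ge2$, and so
$$\operatorname*{colim}_k\tau\Psi_{p^n}(k)\xrightarrow{\ \simeq\ }\tau(\mathbb S).$$

Choose $k$ such that the unit of $\pi_0\tau(\mathbb S)$ lifts to $\pi_0\tau\Psi_{p^n}(k)$. By (F3), $\Psi:=\Psi_{p^n}(k)$ is $S^{-V_k}\wedge\Phi_nS^{V_k}$. By duality, the choice of $k$ says that the canonical map $A\to(E\wedge A)^{tG}$ lifts to $(L_{K(n)}(E\wedge\Psi)\wedge A)^{tG}$.

Suspend $s$ times and compose with $S^0\to S^{k\lambda}$. Then $X^G\to(E\wedge X)^{tG}$ lifts to $(L_{K(n)}(E\wedge\Psi)\wedge X)^{tG}$. Finally, compose with the assembly map
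$$\Psi\wedge X=\Phi_n(S^{V_k})\wedge\Sigma^{s-2k-3}A\longrightarrow\Phi_nX,$$
which is compatible with $\eta$. ∎

## 4. An invariant of maps into a based-free complex

Fix a finite based-free $G$-complex $M$.

The $\infty$-category of pointed genuine $G$-spaces has compact projective generators $S^0$ and $G_+$. It is therefore freely generated under sifted colimits by the finite pointed $G$-sets [L1, 5.5.8.15 and 5.5.8.22]. Consequently, every functor $\mathcal F$ from it to a cocomplete $\infty$-category has an essentially unique *approximation*. By this we mean a map $\mathcal F'\to\mathcal F$ that is an equivalence on finite pointed $G$-sets and whose source preserves sifted colimits. It is given by left Kan extension.

Define $\mathcal A$ and $\mathcal B$ to be the approximations
$$\mathcal A(C)\to F\big(\Sigma_G^\infty\operatorname{Map}(C,M),\mathbb S_G\big),\qquad
\mathcal B(C)\to F\big(\Sigma^\infty\operatorname{Map}^G(C,M),\mathbb S\big).$$
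The first takes values in genuine $G$-spectra and the second in spectra. They come with *evaluation pairings*
$$\mathcal A(C)\wedge\operatorname{Map}(C,M)\to\mathbb S_G,\qquad
\mathcal B(C)\wedge\operatorname{Map}^G(C,M)\to\mathbb S.$$

**Lemma 4.** *The following identifications hold, naturally in $C$ and compatibly with evaluation.*

(a) *$\mathcal A(C)^{\phi G}\simeq\mathcal B(C)\simeq\mathcal B(C/C^G)$.*

(b) *The Borel spectrum underlying $\mathcal A(C)$ is $\mathcal B(G_+\wedge C)$, with the action given by right translation on $G_+$.*

*Proof.* If $C$ is a finite pointed $G$-set, then $\operatorname{Map}(C,M)$ is a finite product of copies of $M$, and has the equivariant homotopy type of a finite $G$-complex. Geometric fixed points preserve colimits and commute with duality for finite $G$-complexes. So $\mathcal A^{\phi G}$ is an approximation of the functor defining $\mathcal B$.

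Since $M^G=*$, we have $\operatorname{Map}^G(C/C^G,M)=\operatorname{Map}^G(C,M)$. The functor $C\mapsto C/C^G$ preserves colimits and finite pointed $G$-sets. So $C\mapsto\mathcal B(C/C^G)$ is another approximation of the same functor. Uniqueness gives (a).

Part (b) follows in the same way from $\operatorname{Map}^G(G_+\wedge C,M)=\operatorname{Map}(C,M)$. ∎

Let $\mathcal C$ be the $\infty$-category of finite based-free $G$-complexes. As a pointed $\infty$-category with finite colimits, it is freely generated by $G_+$ with its $G$-action. Thus a functor $\mathcal C\to\mathrm{Sp}$ preserving finite colimits is determined by its value at $G_+$, viewed as a Borel spectrum. The same holds for functors $\mathcal C^{\mathrm{op}}\to\mathrm{Sp}$ preserving finite limits, and for natural transformations between functors of either kind. In particular, (F2) gives a natural equivalence
$$\Phi_n\operatorname{Map}^G(C,Y)\simeq F(C,\Phi_nY)^{hG}\qquad(C\in\mathcal C).\tag{2}$$

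**Lemma 5.** *There are a Borel spectrum $D$, a natural map $\ell:\mathcal B(C)\to(C\wedge D)_{hG}$ for $C\in\mathcal C$, and Borel maps $c_n:\Phi_nM\to F(D,E_n)$ for all $n\ge1$, with the following properties.*

(a) *For $C\in\mathcal C$, the map $\ell$ induces an equivalence $\operatorname{colim}_j\Sigma^{-j}\mathcal B(\Sigma^jC)\simeq(C\wedge D)_{hG}$.*

(b) *For $C\in\mathcal C$, the map $\Phi_n\operatorname{Map}^G(C,M)\to F(\mathcal B(C),E_n)$ induced by evaluation is, naturally in $C$, the composite*
$$F(C,\Phi_nM)^{hG}\xrightarrow{c_n}F(C,F(D,E_n))^{hG}=F((C\wedge D)_{hG},E_n)\xrightarrow{\ell^*}F(\mathcal B(C),E_n).$$

(c) *For any finite pointed $G$-complex $C$, the Borel map*
$$F(C,\Phi_nM)=\Phi_n\operatorname{Map}(C,M)\to F(\mathcal A(C),E_n)$$
*induced by evaluation is $F(C,c_n)$ followed by an $E_n$-linear Borel map $F(C,F(D,E_n))\to F(\mathcal A(C),E_n)$.*

*Proof.* The functor $\mathcal B|_{\mathcal C}$ is reduced. Its linearization $\operatorname{colim}_j\Sigma^{-j}\mathcal B\Sigma^j$ preserves finite colimits, and is initial among such functors receiving a map from $\mathcal B$ [L2, §6.1.1]. It therefore has the form $C\mapsto(C\wedge D)_{hG}$. This defines $D$ and $\ell$ and proves (a).

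By (2), the map induced by evaluation is adjoint to a natural map
$$\mathcal B(C)\to F\big(F(C,\Phi_nM)^{hG},E_n\big).$$
The target preserves finite colimits in $C$, so this map factors through $\ell$. Taking adjoints again gives a natural transformation
$$F(C,\Phi_nM)^{hG}\to F(C,F(D,E_n))^{hG}.$$
It is induced by its value at $G_+$, which we call $c_n$. This proves (b).

For (c), apply (b) to $G_+\wedge C\in\mathcal C$ with its right translation action, and use Lemma 4(b). ∎

Note that $D$ does not depend on $n$.

**Definition.** A pointed $G$-map $f:Y\to M$ is *$n$-visible* if the composite
$$\delta_n(f):\ (\Phi_nY)_{hG}\xrightarrow{\ \mathrm{norm}\ }(\Phi_nY)^{hG}\xrightarrow{(c_n\circ\Phi_nf)^{hG}}F(D,E_n)^{hG}=F(D_{hG},E_n)$$
is not null.

An $n$-visible map cannot factor equivariantly through a pointed $G$-space whose underlying space is contractible, because $\Phi_n$ vanishes on such a space.

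## 5. Construction of the tower

**Proposition 6.** *Let $n\ge2$, and let $f:Y\to M$ be $(n-1)$-visible. Then there are a finite based-free $G$-complex $Y'$ and a nonequivariantly null $G$-map $Y'\to Y$ whose composite with $f$ is $n$-visible.*

*Proof.* Put $h=n-1$ and $E=E_n$.

*Step 1: reduction to finite data.* By hypothesis, the pairing $(\Phi_hY)^{hG}\wedge D_{hG}\to E_h$ is not null. By Lemma 5(a),
$$D_{hG}=\operatorname*{colim}_q\,(U_{q+}\wedge D)_{hG}=\operatorname*{colim}_q\operatorname*{colim}_j\Sigma^{-j}\mathcal B(\Sigma^jU_{q+}).$$
By (F5), the pairing remains non-null on the term indexed by some $j,q\ge1$. Fix these, and for $i\ge q$ put
$$C_i=S^{j-1}\wedge S^{i\lambda},\qquad \bar C_i=C_i/C_i^G=\Sigma^jU_{i+}.$$
By (2) and Lemma 5(b), the composite
$$\Sigma^{-j}(\Phi_hY)^{hG}\to\Phi_h\operatorname{Map}^G(\bar C_q,Y)\xrightarrow{f}\Phi_h\operatorname{Map}^G(\bar C_q,M)\to F(\mathcal B(\bar C_q),E_h)\tag{3}$$
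is not null, where the last arrow is induced by evaluation. By (2), the first arrow factors through $\Phi_h\operatorname{Map}^G(\bar C_i,Y)$ for every $i\ge q$.

By (F1) and (F5), we can choose

- a finite spectrum $R$ with a map $R\to\mathcal B(\bar C_q)$, and
- a finite spectrum $A$ of type at least $h$ with a map $\alpha:A\to\Sigma^{-j}(\Phi_hY)^{hG}$,

such that the map $A\to F(R,E_h)$ obtained from (3) is not null. Its target is $K(h)$-local, so $A$ has type exactly $h$. After precomposing with a high iterate of a $v_h$ self-map, we may assume that $A$ is a finite complex with an unstable $v_h$ self-map.

Let $k$ be given by Lemma 3 for $A$. By (F2), the image of $\alpha$ in $[A,\Phi_h\operatorname{Map}^G(\bar C_{q+k+1},Y)]$ is represented by a map of spaces
$$b:\Sigma^sA\to\operatorname{Map}^G(\bar C_{q+k+1},Y)$$
with $s\ge2k+3$. Restricting to $\bar C_q$ and composing with $f$ gives $b_0:\Sigma^sA\to\operatorname{Map}^G(\bar C_q,M)$.

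The composite of $b_0$ with the evaluation map to $\Omega^\infty F(R,E_h)$ represents, in the sense of (F2), our nonzero class in $[A,F(R,E_h)]$. So this composite is essential. In other words, the stable map
$$\psi_0:\ R\wedge\Sigma^sA\to\mathcal B(\bar C_q)\wedge\operatorname{Map}^G(\bar C_q,M)\to\mathbb S$$
is nonzero in $E_h^0(R\wedge\Sigma^sA)$.

*Step 2: the nonequivariantly null map.* Put $X=S^{k\lambda}\wedge\Sigma^sA$, $C=C_q$ and $Y''=X\wedge C$. Define
$$g:\ Y''=\Sigma^sA\wedge C_{q+k}\hookrightarrow\Sigma^sA\wedge C_{q+k+1}\to\Sigma^sA\wedge\bar C_{q+k+1}\to Y,$$
where the last map is adjoint to $b$. The inclusion $S^{(q+k)\lambda}\subset S^{(q+k+1)\lambda}$ is nonequivariantly null, and hence so is $g$.

Let $\gamma:X\to\operatorname{Map}(C,M)$ be the adjoint of $fg$. By construction $\gamma^G=b_0$.

*Step 3: a nonzero Tate class.* Lemma 4(a) gives
$$\mathcal B(\bar C_q)=\mathcal A(C)^{\phi G}=\operatorname*{colim}_r\,(S^{r\lambda}\wedge\mathcal A(C))^G.$$
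Since $R$ is finite, the map $R\to\mathcal B(\bar C_q)$ is the geometric fixed point map of a genuine $G$-map $\widetilde R\to\mathcal A(C)$, where $\widetilde R=S^{-r\lambda}\wedge R$ for some $r$. Together with $\gamma$ and evaluation, it gives a genuine $G$-map
$$\psi:\widetilde R\wedge X\to\mathbb S_G\qquad\text{with}\qquad\psi^{\phi G}=\psi_0.$$

Let $\psi_E:E\wedge X\to F(\widetilde R,E)$ be the associated $E$-linear Borel map. By (1), $F(\widetilde R,E)^{tG}=F(R,E^{tG})$. Under this identification, the composite
$$X^G\to(E\wedge X)^{tG}\xrightarrow{\psi_E^{tG}}F(\widetilde R,E)^{tG}$$
is the image of $\psi_0$ in $(E^{tG})^0(R\wedge X^G)$. It is nonzero by Lemma 1, applied to the dual of $R\wedge X^G$. By Lemma 3, it follows that
$$(\psi_E\circ\hat\eta)^{tG}:(\widehat\Phi_nX)^{tG}\to F(\widetilde R,E)^{tG}\quad\text{is nonzero on }[X^G,-].\tag{4}$$

*Step 4: $fg$ is $n$-visible.* Let $\hat c:\widehat\Phi_nY''\to F(D,E)$ be the $E$-linear extension of $c_n\circ\Phi_n(fg)$. The map $\gamma$ factors as $X\to\operatorname{Map}(C,Y'')\to\operatorname{Map}(C,M)$. So, by Lemma 5(c), the Borel map $\psi_E\circ\hat\eta$ factors as
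$$\widehat\Phi_nX\to F(C,\widehat\Phi_nY'')\xrightarrow{F(C,\hat c)}F(C,F(D,E))\to F(\widetilde R,E).$$
By (4), $F(C,\hat c)^{tG}$ is nonzero on $[X^G,-]$. Since $X^G$ is finite, (1) shows that $(S^{i\lambda}\wedge F(C,\hat c))^{hG}$ is not null for some $i$.

The representation $\lambda$ is complex, so a Thom class gives an equivalence $E\wedge S^\lambda\simeq\Sigma^{2p-2}E$ of Borel $E$-modules. As $C=S^{j-1}\wedge S^{q\lambda}$ and $\hat c$ is $E$-linear, the map $S^{i\lambda}\wedge F(C,\hat c)$ is equivalent to a shift of $\hat c$. Hence $\hat c^{\,hG}$ is not null.

By (F4), the $E$-linear map
$$E\wedge(\Phi_nY'')_{hG}\to(\widehat\Phi_nY'')_{hG}\xrightarrow{\ \mathrm{norm}\ }(\widehat\Phi_nY'')^{hG}$$
is a $K(n)$-equivalence. The target of $\hat c^{\,hG}$ is $K(n)$-local, so the composite of this map with $\hat c^{\,hG}$ is not null. That composite is the $E$-linear extension of $\delta_n(fg)$. Thus $\delta_n(fg)$ is not null.

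*Step 5: making the source based-free.* The space $\bigcup_iU_i$ is contractible. By (F2),
$$\operatorname*{colim}_i\big(\Phi_n(U_{i+}\wedge Y'')\big)_{hG}\to(\Phi_nY'')_{hG}$$
is therefore a $T(n)$-equivalence. By (F5), the restriction of $\delta_n(fg)$ to the $i$-th term is non-null for some $i$. Take $Y'=U_{i+}\wedge Y''$, mapping to $Y$ by the projection to $Y''$ followed by $g$. ∎

**Proof of Theorem C.** Let $A_1$ be a finite complex of type $1$ with an unstable $v_1$ self-map, such as a mod $p$ Moore space of high dimension. Let $M=\Gamma_+\wedge A_1$. This is a finite based-free $G$-complex.

We show that $\mathrm{id}_M$ is $1$-visible. By (F2), the identity of $A_1$ defines a stable map $A_1\to\Phi_1A_1$. Let $\omega$ be its composite with $\Phi_1A_1\to E_1\wedge A_1$. Then $\omega\neq0$, because the unit $A_1\to E_1\wedge A_1$ stays nonzero after precomposition with any iterate of the self-map.

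Assembly gives Borel maps
$$\Gamma_+\wedge A_1\to\Phi_1M\to E_1\wedge M$$
with composite $\Gamma_+\wedge\omega$. On homotopy orbits this composite is $(G\backslash\Gamma)_+\wedge\omega$, which has $\omega$ as a retract and so is not null. The norm of $E_1\wedge M$ is an equivalence, since $M$ is finite and based-free. Hence $(\Phi_1M)_{hG}\to(E_1\wedge M)^{hG}$ is not null.

Lemma 5(c) with $C=S^0$ shows that $\Phi_1M\to E_1\wedge M=F(\mathcal A(S^0),E_1)$ factors through $c_1$. So $\delta_1(\mathrm{id}_M)$ is not null.

Starting from $Y_1=M$, apply Proposition 6 repeatedly. This gives nonequivariantly null maps $Y_{n+1}\to Y_n$ such that each $f_n$ is $n$-visible. Both assertions follow. ∎

## 6. Proof of Theorem A

We use these standard facts about Z-sets [C]. Points of $Q$ are Z-sets. Removing a Z-set from an open subset of $Q$ does not change its homotopy type. Homeomorphisms between Z-sets of $Q$ extend to homeomorphisms of $Q$. By Chapman's complement theorem, Z-sets of the same shape have homeomorphic complements.

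Choose $G\subset\Gamma$ of prime order, and take the tower of Theorem C, with $M=Y_1$. Put
$$W_n=\Gamma_+\wedge_GY_n,\qquad P=\prod_nW_n,\qquad W=\varprojlim W_n\subset P.$$
The $W_n$ are compact ANRs, and $\Gamma$ acts based-freely on the compact metrizable space $P$.

**The compactum $W$ has trivial shape.** Cover $\Gamma/G$ by compact sets $B_1,\dots,B_N$, each contained in an open set over which $\Gamma\to\Gamma/G$ is trivial. Consider the bundle map
$$\Gamma\times_GY_{n+i}\to\Gamma\times_GY_{n+i-1}.$$
Apply a pointed null-homotopy of $Y_{n+i}\to Y_{n+i-1}$ in a trivialization, cut off by a bump function. This deforms the bundle map, fibrewise and preserving base points, to one that sends each fibre over $B_i$ to its base point. The composite of these $N$ deformed maps sends every fibre to its base point. So $W_{n+N}\to W_n$ is null-homotopic for all $n$, and $W$ has trivial shape.

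**The action.** By the slice theorem, each free orbit in $P$ has an invariant neighbourhood admitting an equivariant map to $\Gamma$. Combining such maps with invariant bump functions gives equivariant maps $P\to\operatorname{Cone}(\Gamma)$, and countably many of these separate points.

Use these maps as the even coordinates of an equivariant embedding $P\subset Q_\Gamma$, and let all odd coordinates be the vertex. Replacing a distant odd coordinate by a non-vertex point moves $Q_\Gamma$ off $P$ by an arbitrarily small amount. So $W$ is a Z-set.

By the complement theorem, $Q_\Gamma\setminus W\cong Q\setminus\{\text{point}\}$. Taking one-point compactifications gives
$$Q':=Q_\Gamma/W\cong Q.$$
The set $W$ is invariant and contains the fixed point of $Q_\Gamma$. Hence $\Gamma$ acts based-freely on $Q'$, with fixed point $*=[W]$.

**The action is not standard.** Let $\varphi:P\to W_1\to M$ be the projection followed by the action map $\Gamma_+\wedge_GM\to M$. A finite $G$-complex is a $G$-ANR, so $\varphi$ extends to a $G$-map on an open $G$-invariant neighbourhood $O$ of $P$ in $Q_\Gamma$.

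Define pointed $G$-maps $e_n:Y_n\to P$ as follows. The first $n$ coordinates of $e_n(y)$ are the images of $[1,y]\in W_n$ in $W_1,\dots,W_n$, and the other coordinates are base points. Then $\varphi e_n=f_n$. The compact subsets of $P$ on which the first $n$ coordinates are compatible decrease to $W$. So every neighbourhood of $W$ contains $e_n(Y_n)$ for large $n$.

Suppose that $O/W$ contains an invariant contractible open neighbourhood $V$ of $*$. Let $\widetilde V\subset O$ be its preimage. Removing Z-sets gives
$$\widetilde V\simeq\widetilde V\setminus W\cong V\setminus\{*\}\simeq V,$$
so $\widetilde V$ is contractible. For large $n$, the map $f_n$ then factors equivariantly as
$$Y_n\xrightarrow{e_n}\widetilde V\xrightarrow{\varphi}M.$$
This contradicts Theorem C.

So $*$ has no basis of invariant contractible open neighbourhoods. The fixed point of $Q_\Gamma$ does have such a basis: take open subcones in finitely many coordinates and the whole cone in the others. The two actions are therefore not conjugate. ∎

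## 7. Proof of Theorem B

By [HJ], $\mathcal K_0^d$ is a Hilbert cube. The compact sets with $0$ in their interior form an open subset, on which the topology is that of the Hausdorff metric.

**Part 1.** Write $[L_0,L_1]=\{L:L_0\subset L\subset L_1\}$. The sets $J_t=[t^{-1}K,tK]$, for $t>1$, form a neighbourhood basis at $K$. Choose $t_0$ such that $\beta$ reverses inclusion on $J_{t_0}$. For $t$ close to $1$, both $J_t$ and $\beta(J_t)$ lie in $J_{t_0}$. Since $\beta$ is an involution, it follows that
$$\beta(J_t)=[\beta(tK),\beta(t^{-1}K)].$$

The interior of an interval $[L_0,L_1]\subset J_{t_0}$ consists of those $L$ whose support functions satisfy $h_{L_0}<h_L<h_{L_1}$ on the unit sphere. It is thus closed under Minkowski convex combinations. Hence the interiors of the sets $J_t\cap\beta(J_t)$ form a basis of invariant contractible open neighbourhoods of $K$. By Wong's theorem, $\beta$ is standard.

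**Part 2.** By [HJ, Theorem 1], we may identify $\mathcal K_0^d$ with $Q$, polarity with $\sigma$, and $\mathbb B$ with $0$. Choose $k\ge1$ and $0<\varepsilon<1$ such that
$$N=[-\varepsilon,\varepsilon]^k\times\prod_{i>k}[-1,1]\subset\mathcal U.$$
The involution $\sigma|_N$ is standard. Carry out the construction of §6 inside $N$, embedding $P$ in the even coordinates beyond the $k$-th. Then $W$ misses the frontier $\partial N$ of $N$ in $Q$.

Both $N$ and $N/W$ are Hilbert cubes. In each, the union of $\partial N$ and the fixed point is a Z-set. So there is a homeomorphism $N/W\to N$ that is the identity on $\partial N$ and sends $[W]$ to $0$. Extend it by the identity to a homeomorphism $Q/W\to Q$, and use it to transport the involution of $Q/W$ to $Q$.

The resulting involution equals $\sigma$ outside $N$ and fixes only $0$. By §6, its fixed point has no basis of invariant contractible open neighbourhoods. It is therefore not conjugate to $\sigma$. ∎
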